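\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\def\C{{\mathbb C}}
\def\Z{{\mathbb Z}}
\def\T{{\mathbb T}}
\def\CP{{\mathbb C\mathbb P}}
\def\RP{{\mathbb R\mathbb P}}
\def\cS{{\mathcal S}}
\def\cT{{\mathcal T}}
\def\cW{{\mathcal W}}
\def\cN{{\mathcal N}}
\def\ba{{\mathbf a}}
\def\bL{{\bar\Lambda}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\Se}{Se}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\im}{Im}
\newcommand\Gal[1]{{#1}_{\operatorname{Gal}}}

\begin{document}

\title{The topological type of a generic projection}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a simply connected surface, embedded by a sufficiently ample line bundle $L$. Assume that $K_X$ and $L$ span a primitive sublattice of rank two, and that $X$ degenerates to a surface with a point $z^2=x^3+y^{12}$. We prove that the generic projection $X\to\CP^2$, with its branch curve and its Galois cover, is determined up to homeomorphism by four Chern numbers.

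It follows that any finitely many simply connected surfaces with the same geometric genus $p_g>0$ have blow-ups with topologically equivalent generic projections. In particular, the topology of a branch curve determines neither its braid monodromy nor the Kodaira dimension of the surface.
\end{abstract}

\maketitle

\section{Overview}

A smooth surface $X\subset\CP^N$ of degree $n$ becomes an $n$-sheeted cover of $\CP^2$ under a generic projection. The branch curve $B$ is irreducible, and has only nodes and cusps. Moishezon and Teicher proposed to use $B$ to distinguish surfaces with the same classical invariants. The available invariants form a chain, in which each term determines the next:
\begin{multline*}
\text{braid monodromy}\;\Longrightarrow\;\text{diffeomorphism type of }(\CP^2,B)\\
\Longrightarrow\;\text{homeomorphism type of }(\CP^2,B)\;\Longrightarrow\;\pi_1(\CP^2-B).
\end{multline*}
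The first implication is due to Kulikov and Teicher \cite{KT}.

Most of the work has gone into the last term and its subquotients, such as the fundamental group of the Galois cover $\Gal X$ and its Coxeter quotient. They were computed for $\CP^1\times\CP^1$ \cite{MT}, for $\CP^1\times\T$ \cite{AGTV} and for $\T\times\T$ (\cite{ATV} and \cite{ATV2}), where $\T$ is an elliptic curve. The answers were always governed by elementary topology, as observed at the end of \cite{ATV}. Liedtke \cite{Li} explained this for a large quotient of $\pi_1(\Gal X)$, and Auroux, Donaldson, Katzarkov and Yotov \cite{ADKY} conjectured a homological description of $\pi_1(\CP^2-B)$ for simply connected $X$.

One may still hope that a finer topological invariant does what the groups were meant to do: the homotopy type of the complement, the intersection forms of its covers, or the action of $S_n$ on $\Gal X$. In this paper we determine the homeomorphism type of the pair itself for a large class of surfaces. In this class, none of these invariants sees more than the Chern numbers.

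Let $X$ be a simply connected smooth complex projective surface with canonical class $K$. A line bundle $L$ is \emph{$k$-jet ample} if $H^0(L)\to\bigoplus L/\mathfrak m_{z_i}^{k_i}L$ is onto for distinct points $z_i$ whenever $\sum k_i\le k+1$. We call the pair $(X,L)$ \emph{primitive} if
$$H_2(X,\Z)\longrightarrow\Z^2,\qquad \alpha\mapsto(L\alpha,K\alpha)$$
is onto. We say that it has a \emph{deep degeneration} if $X$, embedded by $|L|$, is a fiber of a flat family in $\CP^N$ over a connected Riemann surface, and another fiber is reduced and has a point isomorphic to $z^2=x^3+y^{12}$. For example, a sufficiently ample divisor in a threefold has such a degeneration, when $L$ comes from a sufficiently ample bundle on the threefold.

\begin{theorem}\label{main}
There is an absolute constant $k_0$ with the following property. Let $(X_1,L_1)$ and $(X_2,L_2)$ be primitive pairs, with $X_i$ simply connected and $L_i$ $k_0$-jet ample. Assume that one of them has a deep degeneration. Let $B_1,B_2$ be the branch curves of their generic projections. Then the following are equivalent.
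\begin{enumerate}
\item[(a)] The two pairs have the same numbers $L^2$, $KL$, $K^2$ and $c_2$.
\item[(b)] $(\CP^2,B_1)$ and $(\CP^2,B_2)$ are homeomorphic.
\item[(c)] A homeomorphism of $\CP^2$, isotopic to the identity, takes $B_1$ to $B_2$. It lifts to a homeomorphism $X_1\to X_2$, and to an $S_n$-equivariant homeomorphism of the Galois covers.
\end{enumerate}
\end{theorem}

Since the degeneration is required on one side only, all the hypotheses can be arranged by blowing up.

\begin{theorem}\label{bir}
Let $Y_1,\dots,Y_l$ be simply connected smooth projective surfaces with the same geometric genus $p_g\ge1$. Then they have blow-ups $X_1,\dots,X_l$, with projective embeddings, whose generic projections are all equivalent in the sense of Theorem~\ref{main}(c).
\end{theorem}

\begin{cor}\label{exotic}
For every $l$ there are $l$ irreducible plane algebraic curves, with only nodes and cusps, which are topologically isotopic, while the pairs $(\CP^2,B_j)$ are pairwise non-diffeomorphic. Their braid monodromy types are distinct. They can be chosen to be branch curves of generic projections, one from a surface of general type and the others from elliptic surfaces.
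\end{cor}

The known homeomorphic but non-isotopic branch curves of Kharlamov and Kulikov \cite{KK} are complex conjugate, and so are diffeomorphic; the same holds for the curves in \cite{RS}. Finashin \cite{Fi} constructed exotic copies of smooth plane curves, but the copies are not algebraic.

The proof goes along the following lines. In Section~\ref{sec:group} we find the group $G=\pi_1(\CP^2-B)$; it is finite, and it is the group predicted in \cite{ADKY}. In Sections \ref{sec:covers}--\ref{sec:stable} we identify neighborhoods of $B_1$ and $B_2$, and correct the identification so that Kreck's theorem \cite{Kr} applies. The pairs then become diffeomorphic after adding copies of $S^2\times S^2$.

It remains to remove these copies. The cancellation theorem of Hambleton and Kreck \cite{HK} needs an $S^2\times S^2$ summand, and no subset of $\CP^2$ has one. In Section~\ref{sec:cancel} we prove a cancellation theorem which needs instead two planes with intersection number $1-t$, where $t$ is a meridian. The degeneration supplies these planes (Section~\ref{sec:top}). The idea that an algebraic curve carries such topologically trivial handles goes back to Rudolph \cite{Ru}; see also \cite{LW} and \cite{BFLL}, and \cite{CP} for cancellation when the group is $\Z$. The applications are in Section~\ref{sec:ex}.

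\section{The group associated to a primitive pair}\label{sec:group}

From now on $(X,L)$ is a primitive pair, $X$ is simply connected, and $L$ is $k_0$-jet ample, with $k_0\ge10$. A generic projection $f$ has only folds $(x,y^2)$ and cusps $(x,y^3+xy)$. Its ramification curve $R\in|K+3L|$ is the normalization of $B$ (see \cite[Section 1]{Li}). Let $d$, $g$, $c$, $\delta$ be the degree, the genus, and the numbers of cusps and nodes of $B$. The classical formulas (see \cite{CMT}) are
\begin{equation}\label{numbers}
\begin{gathered}
n=L^2,\qquad d=3L^2+KL,\qquad 2g-2=(2K+3L)(K+3L),\\
c=12L^2+9KL+2K^2-c_2,\qquad \delta=\tfrac12(d-1)(d-2)-g-c.
\end{gathered}
\end{equation}
In particular $d$ is even. We will use the estimates
\begin{equation}\label{large}
n\ge k_0,\qquad g>n,\qquad \delta>n.
\end{equation}
Indeed, $L$ has degree at least $k_0$ on every curve, so $n\ge k_0$, and $K+L$ is nef by the cone theorem. Hence $2g-2\ge d\ge2n$. The dual curve has degree $2d+2g-2-c>0$, and $g-1=R^2-\frac32d\le d^2/n-\frac32d$ by the Hodge index theorem. Together these give $\delta>(\frac12-\frac3n)d^2+d$.

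Let $\pi=\pi_1(\CP^2-B)$, let $\psi\colon\pi\to S_n$ be the monodromy, and let $\lk\colon\pi\to\Z/d$ be the abelianization. Put
$$G=\{(\sigma,i)\in S_n\times\Z/d\;:\;\sgn\sigma=(-1)^i\}.$$

\begin{theorem}\label{group}
The map $(\psi,\lk)\colon\pi\to G$ is an isomorphism.
\end{theorem}

For the proof we let the projection move. Let $\cS$ be the variety of triples $s=(s_0,s_1,s_2)$ of sections of $L$ with no common zero, and write $s'=(s_1,s_2)$. Each $s$ defines a finite map to $\CP^2$, with a branch divisor $B_s$ of degree $d$. The fiber over $o=(1:0:0)$ is the zero scheme of $s'$. Let $\cW=\{s\in\cS: o\notin B_s\}$. Loops of generic triples act on $\pi=\pi_1(\CP^2-B_s,o)$ by parallel transport. The next lemma is in the spirit of \cite{Sh}.

\begin{lemma}\label{action}
Parallel transport defines an action of $\pi_1(\cW)$ on $\pi$. For every $\gamma\in\pi$, some element of $\pi_1(\cW)$ acts as conjugation by $\gamma$, and permutes the sheets as $\gamma$ does.
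\end{lemma}

\begin{proof}
We first check that the triples with non-reduced $B_s$ have codimension at least two in $\cS$. Otherwise, by homogeneity under $\mathrm{GL}_3$, there is a subvariety of codimension two on which $o$ lies in a multiple component of $B_s$. If $B_s$ is singular at $o$, then the fiber has two non-reduced points, or a curvilinear point of length at least three, or a point where $ds'=0$. By jet ampleness these conditions define irreducible families, of codimensions $2$, $2$ and $4$. A general member of the first has a node at $o$, and a general member of the second has a cusp. This is a contradiction.

Let $\cT$ be the variety of pairs $(s,p)$ with $B_s$ reduced and $p\notin B_s$. Over a Zariski open subset of $\cS$ it is a fiber bundle $\cT_0$. The group $\pi_1(\cT_0)$ acts on $\pi$, and loops in the fiber act by conjugation. The kernel of $\pi_1(\cT_0)\to\pi_1(\cT)$ is normally generated by small loops near points $(s,p)\in\cT$. Take a line through $p$ transversal to $B_s$. Nearby, the punctured lines form a trivial family, and by Zariski's theorem each carries the whole fundamental group of its fiber. So small loops act trivially, and $\pi_1(\cT)$ acts on $\pi$.

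Finally, $\cT\to\CP^2$ is a homogeneous bundle, whose fiber over $o$ is $\cW$ minus a subset of codimension two. Hence $\pi_1(\cW)$ maps onto $\pi_1(\cT)$, compatibly with the permutation of the sheets.
\end{proof}

The blow-up of the diagonal in $X\times X$ parametrizes ordered subschemes $\xi$ of length two. Let $\widehat\cW$ be the variety of pairs $(\xi,s)$, $s\in\cS$, such that the zero scheme of $s'$ is the disjoint union of $\xi$ and $n-2$ reduced points. It is open in a vector bundle over the blow-up. Let $D\subset\widehat\cW$ be the smooth irreducible divisor where $\xi$ is not reduced. Then $\cW_2=\widehat\cW-D$ is the cover of $\cW$ on which two sheets are marked. Call a loop in $\cW_2$ \emph{peripheral} if it lies in a thin tubular neighborhood of $D$, where we also put the base point.

\begin{lemma}\label{periph}
The group $\pi_1(\cW_2)$ is generated by peripheral loops.
\end{lemma}

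\begin{proof}
We use \cite[Lemma 1.5]{No}: a smooth surjective morphism $P\to Q$ of smooth varieties, with connected general fiber $P_q$, gives an exact sequence $\pi_1(P_q)\to\pi_1(P)\to\pi_1(Q)\to1$.

Let $J$ be the space of triples consisting of a point $z\in X$, a non-zero vector in $L_z$, and an isomorphism $T_zX\to L_z^{\oplus2}$. It is a bundle over $X$ with fiber $\C^*\times\mathrm{GL}_2(\C)$. Up to signs, the boundary map $\pi_2(X)\to\Z^2$ is $\alpha\mapsto(L\alpha,(K+2L)\alpha)$. The pair is primitive, so $J$ is simply connected. So is the space $J_2$ of pairs of such triples over distinct points, since its complement in $J\times J$ has codimension two.

Recording $s_0$ and $ds'$ at the marked points gives a smooth surjection $\cW_2\to J_2$. Its fibers are Zariski open in the affine spaces $s+(V_1\oplus V_2\oplus V_2)$, where $V_j=H^0(I_\xi^jL)$. Thus $\pi_1(\cW_2)$ is generated by loops in a general fiber. The same exact sequence, with Zariski's theorem, shows that the group of a Zariski open subset of a product of affine spaces is generated by general lines through a general point, one line parallel to each factor. So it is enough to consider loops in the three lines
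$$(s_0+u\sigma_0,\,s'),\qquad(s_0,\,s'+u\sigma v_1),\qquad(s_0,\,s'+u\sigma v_2)\qquad(u\in\C),$$
where $(\xi,s)$, $\sigma_0\in V_1$, $\sigma\in V_2$ and $v_1,v_2\in\C^2$ are general. We choose $(\xi,s,\sigma_0,\sigma)$ on a general arc with parameter $\theta$, which crosses $D$ transversally at a general point when $\theta=0$.

Consider first $\theta=0$. The first line leaves $\widehat\cW$ at $n-2$ distinct values of $u$, one for each unmarked zero. Each of the other lines is a general pencil of divisors containing $\xi$, on the smooth curve $s'\wedge v_i=0$. No unmarked zero meets $\xi$ for finite $u$, because $s'+u\sigma v_i$ generates $I_\xi$ near $\xi$. By jet ampleness, the line leaves $\widehat\cW$ at finitely many values of $u$, and at each of them a single event takes place. Either two unmarked zeros meet at a simple ramification point of the pencil, or one of them crosses $s_0=0$ transversally. These values of $u$ persist, without splitting, when $\theta$ moves. Hence all loops in a bounded part $|u|\le1/r$ are peripheral for small $\theta$. This settles the first line. On the other two, one more bad value comes in from infinity, and we now deal with it.

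At $\theta=0$, let $z_0$ be the support of $\xi$. Choose coordinates on $\C^2$ so that $ds_2(z_0)=0$, and write $uv=(1,\eta)/\epsilon$. The zeros of $s'+u\sigma v$ are given by
$$s_2=\eta s_1,\qquad \epsilon s_1+\sigma=0.$$
For small $(\theta,\epsilon,\eta)$, the solutions away from $z_0$ are simple and avoid $s_0=0$, since $\sigma$ is general. Near $z_0$, the section $\sigma$ is a quadratic form in $s_1,s_2$ with holomorphic coefficients. On the curve $s_2=\eta s_1$ it equals $qs_1^2$, where $q$ is a unit. So for $\epsilon\ne0$ the zeros near $z_0$ form the disjoint union of $\xi$ and the scheme of length two
$$s'=-\epsilon\,(1,\eta)/q.$$
For $\epsilon=0$ this scheme is $\xi$, whose discriminant is $\theta^2$ times a unit. Its discriminant is therefore a unit times $\theta^2+\epsilon\eta'$, for a holomorphic function $\eta'$. At $\theta=0$ the map $s'$ is a fold whose critical values are tangent to the first axis, so $\eta'(0,0,\eta)$ has a simple zero at $\eta=0$. Thus $(\theta,\epsilon,\eta')$ are local coordinates.

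For fixed small $\theta\neq0$, the points of $\cW_2$ in a bidisc $|\epsilon|<r_1$, $|\eta'|<r_2$ form the set
$$\Omega_\theta=\{\epsilon\ne0,\ \epsilon\eta'\ne-\theta^2\}.$$
The function $\epsilon\eta'$ maps $\Omega_\theta$ onto a punctured disc, with annuli as fibers. So every torus $|\epsilon|=r$, $|\eta'|=r'$ in the bidisc, with $rr'>|\theta|^2$, carries all of $\pi_1(\Omega_\theta)$. At $\theta=0$ such a torus lies in $D$.

Now take $v_i=(1,\eta_i)$ with $\eta_i$ general and small, then $r\ll|\eta_i|$, and then $\theta$ small. The part $|u|\ge1/r$ of the line lies in $\Omega_\theta$. Its loops, based on the circle $|u|=1/r$, are homotopic to loops in the torus through their base point. These are peripheral as well.
\end{proof}

\begin{proof}[Proof of Theorem \ref{group}]
Near $D$, the point $o$ is close to a smooth point of $B_s$ at which the marked sheets meet. This gives a distinguished meridian $t\in\pi$, varying continuously, so peripheral loops fix $t$. By the two lemmas, $t$ commutes with every $\gamma\in\pi$ which fixes the two marked sheets. It therefore commutes with the whole preimage of the centralizer of $\psi(t)$.

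All meridians are conjugate, so $\psi$ maps them bijectively onto the transpositions. Let $t_i$ be the meridian over $(i\ i+1)$. By the bijection, the $t_i$ satisfy the braid relations and generate all meridians, and hence $\pi$. Moreover $t_i^2$ is central. The braid group with central $t_i^2$ is $\{(\sigma,i)\in S_n\times\Z:\sgn\sigma=(-1)^i\}$, and $\pi$ is its quotient by a subgroup of $\langle t^2\rangle$. Since the abelianization of $\pi$ is $\Z/d$, this subgroup is $\langle t^d\rangle$.
\end{proof}

Put $m=n-2$. The unramified sheets form an $m$-sheeted cover of the smooth part of $B$, which we call the \emph{residual cover}. By the local models, its monodromy is a transposition around each of the $2\delta$ points of $R$ over the nodes, and is trivial around the cusps.

\begin{lemma}\label{residual}
The residual cover has monodromy group $S_m$.
\end{lemma}

\begin{proof}
Let $s$ vary over the generic triples. The smooth parts of the curves $B_s$ form a bundle with connected fibers. So the monodromy group for one $s$ is normal in the monodromy group of the family. The latter is doubly transitive: the triples $s$, with a non-reduced $\xi$ and two further marked points in one fiber, form an irreducible variety, by jet ampleness. A normal subgroup of a doubly transitive group which contains one transposition contains them all.
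\end{proof}

\section{Covers of a surface via transpositions}\label{sec:covers}

We need a version with boundary of the connectedness of Hurwitz spaces. For $b\ge2m$, the $m$-sheeted covers of a closed surface, with $b$ simple branch points and monodromy group $S_m$, form a connected family \cite[Theorem 1.1]{GHS}.

\begin{lemma}\label{hurwitz}
Let $m\ge5$ and $b\ge2m$. For $i=1,2$, let $\Sigma_i$ be a compact connected oriented surface of genus $g$ with $b+c$ boundary circles. Let $C_i\to\Sigma_i$ be an $m$-sheeted cover with monodromy group $S_m$. Assume that the monodromy is a transposition along the first $b$ circles, and is trivial along the others.
\begin{enumerate}
\item[(a)] $C_i$ is trivial over a subsurface of genus $g$ with connected boundary.
\item[(b)] Let $\phi$ be an orientation preserving isomorphism between the two covers of the boundaries. Let $t''$ be a transposition of two unramified sheets over the first circle. Then $\phi$ or $\phi t''$ extends to an isomorphism from $C_1\to\Sigma_1$ to $C_2\to\Sigma_2$.
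\end{enumerate}
\end{lemma}

\begin{proof}
Fill in the circles with discs. By the quoted theorem, both covers are isomorphic to the following one. It is trivial outside a large disc, and in that disc the monodromies are
$$\underbrace{(1\,2),\dots,(1\,2)}_{b-2m+4},\ (2\,3),(2\,3),\ \dots,\ (m-1\ m),(m-1\ m).$$
This proves (a). For (b) we may assume that the two covers coincide.

Up to isotopy, the automorphisms over one branched circle form the group $S_{m-2}$, since the exchange of the ramified sheets is a full rotation. So the automorphisms of the boundary form the group $(S_{m-2}\wr S_b)\times(S_m\wr S_c)$. The second factor extends, by moving the unbranched discs along loops. Let $\Gamma$ be the subgroup of the first factor which extends.

The half-twist of two consecutive branch points lifts if their transpositions are equal, and otherwise its cube lifts. So $\Gamma$ maps onto $S_b$.

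Let $\sigma=(k\ k+1)$, $k\ge3$, be the monodromy at the $j$th point, and let $i\le3$. Take a thin disc around the arcs from the base point to the points $i$ and $j$, and rotate its interior by a full turn. Since $(1\,2)$ and $\sigma$ commute, this lifts, and inside the disc the lift is the deck transformation $(1\,2)\sigma$. We obtain $\gamma_i\in\Gamma$, which is $\sigma$ on circle $i$, is $(1\,2)$ on circle $j$, and is trivial elsewhere. On the first three circles,
$$\gamma_1\gamma_2^{-1}=(\sigma,\sigma,1),\qquad\gamma_1\gamma_3^{-1}=(\sigma,1,\sigma).$$
So $\Gamma$ contains these triples for all $\sigma\in S_{m-2}$, and their commutators give $A_{m-2}$ on the first circle. Conjugating in $\Gamma$, we get every element of $S_{m-2}^{\,b}$ of even total sign. Thus $\Gamma\cup t''\Gamma$ is the whole group.
\end{proof}

\section{A neighborhood of $B$}\label{sec:nbhd}

Let $N$ be a regular neighborhood of $B$, and let $W$ be the closure of its complement. Then $N$ is the union of small balls around the singular points and a disc bundle over $R^\circ$, the curve $R$ minus $2\delta+c$ discs.

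A principal $G$-bundle amounts to three things: an $n$-sheeted cover; a complex line bundle $\ell$ with a nowhere zero section $F$ of $\ell^d$; and an isomorphism of the sign cover with the double cover $\sqrt F\subset\ell^{d/2}$. A \emph{$G$-structure} on an oriented manifold $M$ is a principal $G$-bundle together with a spin structure on $TM\oplus\ell$.

The manifold $W$ has a $G$-structure. The cover is $f$, the bundle $\ell$ is $\mathcal O(1)$, and $F$ is the equation of $B$. We fix an isomorphism of the two double covers, and use the unique spin structure on $T\CP^2\oplus\mathcal O(1)$. The monodromy of this $G$-bundle is the isomorphism of Theorem~\ref{group}.

A \emph{decoration} of an oriented manifold $M$ is an $m$-sheeted cover $C$, a line bundle $\ell$, and a spin structure on $TM\oplus\ell$. The last two items form a $\mathrm{Spin}^c$ structure. Let $\mathbb S(M)$ be the circle bundle of $\ell^d$. It has a natural $G$-structure: $F$ is the tautological section, the cover is the disjoint union of $C$ and the double cover $\sgn(C)\otimes\sqrt F$, and the vertical bundle $\ell^d$ has the square root $\ell^{d/2}$.

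The differential of $F$ identifies the normal bundle of $R^\circ$ with $\ell^d$. So $R^\circ$ is decorated by the residual cover, and the part of $\partial W$ over $R^\circ$ is $\mathbb S(R^\circ)$, with its natural $G$-structure.

Until the end of Section~\ref{sec:stable}, we consider two primitive pairs which satisfy Theorem~\ref{main}(a). By (\ref{numbers}) they have the same $n,d,g,c,\delta$.

\begin{prop}\label{nbhd}
There is an orientation preserving diffeomorphism $\varphi\colon(N_1,B_1)\to(N_2,B_2)$, which also preserves the orientation of the curves, and is covered by an isomorphism of the $G$-structures on the boundaries.
\end{prop}

\begin{proof}
Match the nodes, match the cusps, and choose holomorphic isomorphisms of the germs. Lift them to $\ell$, so that the equations $F$ correspond, and then to the spin structures and to the covers. Composing if necessary with a transposition of two unramified sheets, we make them compatible with the identification of the sign covers. Choose the tubular neighborhoods so that they correspond near the singular points. We obtain an isomorphism $\partial R_1^\circ\to\partial R_2^\circ$ of decorated circles, and it is enough to extend it to the decorated surfaces.

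By (\ref{large}) and Lemma~\ref{residual}, we can apply Lemma~\ref{hurwitz} with $b=2\delta$. It gives a diffeomorphism $R_1^\circ\to R_2^\circ$ and an isomorphism of the residual covers, possibly twisted by $t''$ along one circle. The obstruction to matching the $\mathrm{Spin}^c$ structures lies in $H^2(R_1^\circ,\partial R_1^\circ)=\Z$. Twice this obstruction is the difference of the degrees of $\ell$ on $R_1$ and $R_2$, which is $d-d=0$.

Suppose that the twist $t''$ occurs, at a node with transpositions $t,t'$. Then $\partial W_2$ is diffeomorphic to $\partial W_1$, and its $n$-sheeted cover is obtained by cutting along the torus over the twisted circle and regluing by $tt''$. So the classes of the two boundaries in $H_3(S_n;\Z/2)$ differ by the $3$-torus spanned by the disjoint transpositions $t,t',t''$. On this torus the permutation bundle has total Stiefel--Whitney class $(1+a_1)(1+a_2)(1+a_3)$, where the $a_i$ are a basis of $H^1$. Thus $w_3\neq0$, and the two classes are distinct. But both vanish, since the covers extend over $W_1$ and $W_2$. Hence there is no twist.
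\end{proof}

\section{The stable type of $B$}\label{sec:stable}

Let $\Omega_4(G)$ be the bordism group of closed smooth $4$-manifolds with a $G$-structure. A surface in $W_i$ misses $B_i$, and so is null-homologous in $\CP^2$. The intersection form of $W_i$ is therefore zero. Hence $W_1\cup_\varphi-W_2$ defines a class of signature zero in $\Omega_4(G)$.

\begin{lemma}\label{bordism}
There is an absolute constant $h$ such that, for $n$ larger than an absolute constant, the classes of signature zero in $\Omega_4(G)$ are generated by manifolds $\mathbb S(M)$, where $M$ is a closed connected decorated $3$-manifold of Heegaard genus at most $h$.
\end{lemma}

\begin{proof}
The groups $H_i(A_m)$ are independent of $m$ when $m$ is large compared to $i$ \cite{Ha}. We take $m=n-2$ in the stable range for $i\le5$. Let $t\in G$ be the meridian over $(n-1\ n)$, and let $G'=A_m\times\langle t\rangle$. Both $G'$ and $G$ are extensions of $\Z/d$, with kernels $A_m$ and $A_n$. So $G'\to G$ is an isomorphism on homology up to degree four, and $\Omega_4(G')\to\Omega_4(G)$ is onto.

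Write $\Omega^c_*$ for $\mathrm{Spin}^c$ bordism. Forgetting $F$, we have a Gysin sequence
\begin{equation}\label{gysin}
\Omega_3^c(BA_m)\stackrel{\mathbb S}{\longrightarrow}\Omega_4(G')\longrightarrow\Omega_4^c(BA_m).
\end{equation}
To see that it is exact, extend $F$ generically over a null-bordism, and remove a tube around its zero set.

In degrees $0$ to $4$, the coefficients of $\Omega^c_*$ are $\Z,0,\Z,0,\Z^2$. The group in degree two is generated by $\CP^1$, and the group in degree four is detected by the signature and by $c_1(\ell)^2$. Since $\ell$ is torsion, a class of signature zero maps into the reduced group $\widetilde\Omega^c_4(BA_m)$. We claim that this group has order at most two. By the Atiyah--Hirzebruch spectral sequence, it is built from subquotients of $H_2(A_m)$ and $H_4(A_m)$.

The group $H_2(A_m)=\Z/2$ is generated by the torus $\RP^1\times\RP^1$ of the Klein subgroup of $A_4$. It contributes the class $\CP^1\times\RP^1\times\RP^1$. We have $\Omega_1^c(B\Z/2)=\Z/2$ and $\Omega_3^c(B\Z/2)=\Z/4$ \cite{BG}. So $\CP^1\times\RP^1$ has order at most two, and is therefore divisible by two. Its product with $\RP^1$ vanishes.

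By the Barratt--Priddy--Quillen theorem \cite{BP}, $BA_\infty$ has the homology of the universal cover of $\Omega^\infty_0S^\infty$. This space has $\pi_2=\Z/2$, generated by $\eta^2$, and $\pi_4=0$. In Whitehead's exact sequence
$$\pi_4\longrightarrow H_4\longrightarrow\Gamma(\pi_2)=\Z/4\longrightarrow\pi_3,$$
the generator of $\Z/4$ maps to $\eta^3\ne0$. Thus $H_4(A_m)$ has order at most two, and the claim follows.

By (\ref{gysin}), the image $\Theta$ of $\Omega_3^c(BA_m)$ has index at most two among the classes of signature zero in $\Omega_4(G)$. Consider the number $w_4(P-\det P)$, where $P$ is the real permutation bundle. It vanishes on $\Theta$, because there $P-\det P$ is pulled back from a $3$-manifold. Now decorate $T^3$ with three disjoint transpositions and with trivial $\ell$. Then $\mathbb S(T^3)$ is a $4$-torus with $w(P)=\prod_{i=1}^4(1+a_i)$ for a basis $a_i$ of $H^1$, and
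$$w_4(P-\det P)=w_4(P)+w_3(P)w_1(P)=5\,a_1a_2a_3a_4\ne0.$$
So $\Theta$ and $\mathbb S(T^3)$ generate.

Finally, $\Omega_3^c(BA_m)\cong H_3(A_m)$ is finite and independent of $m$. It is generated by a fixed finite set of $3$-manifolds, and this gives $h$.
\end{proof}

We now fix $k_0\ge\max(10,h)$, so large that Lemma~\ref{bordism} holds for $n\ge k_0$.

\begin{lemma}\label{reglue}
The map $\varphi$ can be chosen so that $W_1\cup_\varphi-W_2$ is zero in $\Omega_4(G)$.
\end{lemma}

\begin{proof}
Let $\beta$ be an automorphism of the decorated surface $\Sigma=R_1^\circ$, equal to the identity near the boundary. Glue its mapping cylinder to $-(\Sigma\times[0,1])$, to get a closed decorated $3$-manifold $M_\beta$. Regluing a decorated $3$-manifold along $\Sigma$ by $\beta$ changes its bordism class, relative to the boundary, by $[M_\beta]$. Likewise, $\beta$ induces an automorphism of $(N_1,B_1)$, and composing $\varphi$ with it changes the class of $W_1\cup_\varphi-W_2$ by $\pm[\mathbb S(M_\beta)]$. So it is enough to realize each $M$ of Lemma~\ref{bordism}, up to bordism, as some $M_\beta$.

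Since $g>h$, Lemma~\ref{hurwitz}(a) allows us to compress $h$ handles of $\Sigma$ over which the cover is trivial. This gives a decorated compression body $Q$, from a surface $\Sigma'$ to $\Sigma$. It is obtained from $\Sigma'\times[0,1]$ by attaching $h$ one-handles, and the monodromy group of $\Sigma'$ is still $S_m$.

Any other decorated compression body on $\Sigma'$ with $h$ one-handles is isomorphic to $Q$, relative to $\Sigma'$ and the vertical boundary. Indeed, sliding one foot of a handle along a loop in $\Sigma'$, we can make the monodromy along that handle trivial. A $\mathrm{Spin}^c$ structure extends over one-handles uniquely up to isomorphism.

A Heegaard splitting of $M$ of genus $h$ cuts $(\Sigma'\times[0,1])\# M$ into two such compression bodies. So this manifold is $Q\cup_\beta-Q$ for some $\beta$. The double $Q\cup_{\rm id}-Q$ is bordant to $\Sigma'\times[0,1]$ relative to the boundary. Hence $[M_\beta]=[M]$.
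\end{proof}

\begin{theorem}\label{stable}
For some $k$, the restriction of $\varphi$ to the boundary extends to a diffeomorphism
$$W_1\#k(S^2\times S^2)\longrightarrow W_2\#k(S^2\times S^2).$$
\end{theorem}

\begin{proof}
A $G$-structure is a lift of the stable normal bundle to a fibration with total space $B\mathrm{Spin}\times BG$. By Theorem~\ref{group}, the lifts of the $W_i$ are $2$-connected, that is, they are normal $1$-smoothings. Also $\chi(W_i)=1+2g+\delta$ for both $i$. Kreck's theorem \cite[Theorem 2]{Kr} states that a compatible diffeomorphism between the boundaries of two normal $1$-smoothings, of equal Euler characteristic, extends in this way if and only if their union is null-bordant.
\end{proof}

No degeneration has been used so far.

\section{Cancellation over $\Z[G]$}\label{sec:cancel}

In this section $G$ may be any finite group which is normally generated by one element $t$. Let $\Lambda=\Z[G]$, with the involution that inverts the group elements, and let $\tau=1-t$. The augmentation ideal is $I=\Lambda\tau\Lambda$, and $\bar\tau\Lambda=\tau\Lambda$.

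Let $V$ be a finitely generated right $\Lambda$-module, with a hermitian form $\lambda$ which is linear in the second variable. Assume that $\lambda$ is even: each $\lambda(z,z)$ has the form $q+\bar q$. A vector $v$ is \emph{hyperbolic} if $\lambda(v,v)=0$ and $\lambda(V,v)=\Lambda$. We make the hyperbolic vectors into a graph, by joining $v$ and $w$ when $\lambda(v,w)=\pm1$.

\begin{theorem}\label{cancel}
Let $V=M\perp(e\Lambda\oplus e^*\Lambda)$, where $e,e^*$ are isotropic and $\lambda(e,e^*)=1$. Assume that $M$ contains vectors $x_1,x_2,y_1,y_2$ with
\begin{equation}\label{handles}
\begin{gathered}
\lambda(x_i,x_j)=\lambda(y_i,y_j)=0,\qquad\lambda(x_i,y_j)=\delta_{ij}\tau,\\
\lambda(x_i,V)\subseteq\tau\Lambda,\qquad\lambda(y_i,V)\subseteq\tau\Lambda.
\end{gathered}
\end{equation}
Then every hyperbolic vector $v$ with $\lambda(V,v-e)\subseteq I$ is connected to $e$.
\end{theorem}

The proof is a stable range argument, in the manner of \cite{Va} and \cite{HK}. The difficulty is that $I$ may need many generators as a left ideal, while we have only two planes. We begin with a general position lemma.

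Call a tuple $\ba\in\Lambda^j$ \emph{unimodular} if its entries generate $\Lambda$ as a left ideal. By a \emph{test ring} $\bL$ we mean either $\C[G]$, or the quotient of $\Lambda/D\Lambda$ by its radical, for an integer $D\geq2$. Test rings are semisimple, and inherit the involution. Put
$$\Ann\ba=\{r\in\bL:\ba r=0\}.$$
This right ideal is zero if and only if the entries of $\ba$ generate $\bL$ as a left ideal.

\begin{lemma}\label{sieve}
Let $\cN$ be a group of automorphisms of a finitely generated abelian group $V$, with $(\gamma-1)^3=0$ for all $\gamma\in\cN$. Let $\cN_\C$ be its Zariski closure in $\mathrm{GL}(V\otimes\C)$. Let $\ba\colon V\to\Lambda^j$ be additive, and let $v\in V$. Assume:
\begin{enumerate}
\item[(i)] If $\bL$ is a finite test ring, $w\in\cN v$ and $\Ann\ba(w)\ne0$, then some element of $\cN$ makes the annihilator smaller.
\item[(ii)] If $\bL=\C[G]$, $w\in\cN_\C v$ and $\Ann\ba(w)\ne0$, then there is a holomorphic map $\gamma\colon(\C^2,0)\to(\cN_\C,1)$ such that $\gamma(u)$ makes the annihilator smaller for all $u\ne0$.
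\end{enumerate}
Then $\ba(w)$ is unimodular for some $w\in\cN v$.
\end{lemma}

\begin{proof}
By (i), the orbit contains a vector which is unimodular modulo any given integer. Replacing $v$, we may assume that it is unimodular modulo some prime. It is then unimodular over $\C$, and modulo all primes which do not divide some integer $D$.

Let $Z\subset\cN_\C$ be the closed set where $\ba(\gamma v)$ is not unimodular over $\C$. It has codimension at least two. Otherwise, near a general point of some component, $Z$ is a hypersurface on which the annihilator has constant dimension. By (ii), its preimage under a holomorphic map from $\C^2$ would have an isolated point, which is impossible.

The group $\cN_\C$ is unipotent, and $1\notin Z$. So a general one-parameter subgroup misses $Z$. The elements $\gamma\in\cN$ for which $\ba(\gamma v)$ is unimodular modulo $D$ contain a coset of a subgroup of finite index, and so are Zariski dense. Choose one whose one-parameter subgroup misses $Z$.

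The tuple $\ba(\gamma^iv)$ defines a $\Z$-linear map $\Lambda^j\to\Lambda$, which is onto exactly when the tuple is unimodular. Its maximal minors are polynomials in $i$, with no common complex root. So only finitely many primes $p$ can divide all of them at an integer $i$. Since $\gamma^i=1+i(\gamma-1)+\binom i2(\gamma-1)^2$, this happens or not according to $i$ modulo $p^2$. For each such prime take $i\equiv1$ if $p\mid D$, and $i\equiv0$ otherwise.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cancel}]
An isometry which fixes $e$, or fixes $e^*$, preserves their common component in the graph. So we are free to move $v$ by such isometries. If $\lambda(u,u)=\lambda(u,z)=0$ and $\lambda(z,z)=q+\bar q$, we have the Eichler isometry
$$E(u,z,q)\colon\ w\longmapsto w+u\lambda(z,w)-z\lambda(u,w)-uq\lambda(u,w).$$
Let $Y=\Lambda\oplus\tau\Lambda\oplus\tau\Lambda$, and define $\ba\colon V\to Y$ by
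$$\ba(w)=\bigl(\lambda(e^*,w),\ \lambda(x_1,w),\ \lambda(x_2,w)\bigr).$$
Write $\ba(v)=(a,\alpha_1,\alpha_2)$. Our aim is to reach $a=1$, for then $v$ is joined to $e^*$.

\smallskip
\emph{Step 1: we make $\ba(v)$ unimodular.} Let $U=e\Lambda+y_1\Lambda+y_2\Lambda$. By (\ref{handles}), $U$ is isotropic, $\ba(U)=Y$, and
\begin{equation}\label{split}
V=e^*\Lambda+x_1\Lambda+x_2\Lambda+U^\perp.
\end{equation}
Let $\cN$ be generated by the $E(u,z,q)$ with $u\in U$ and $z\in U^\perp$. It acts trivially on $U$, on $U^\perp/U$ and on $V/U^\perp$. In particular it fixes $e$, and preserves the hypothesis on $v$. By Zariski density, $\cN_\C$ contains $E(u,z,\frac12\lambda(z,z))$ for all complex $u$ and $z$ in these subspaces. We check the conditions of Lemma~\ref{sieve}. We work over a test ring, and keep the same letters for the images of our modules and for a vector $v$ in the orbit.

Suppose that $A=\Ann\ba(v)$ is not zero. Choose $\kappa\in A$ which generates a simple right ideal, isomorphic to $\varepsilon\bL$ for a primitive idempotent $\varepsilon$. Since $\kappa=(1-a)\kappa$ and $1-a\in\bL\tau\bL$, the element $\tau$ is non-zero in the simple factor of $\varepsilon$. Applying the involution, it is non-zero in the factor of $\bar\varepsilon$ too. So $\tau\bL$ contains a copy of $\varepsilon\bL$, and a copy of $\bar\varepsilon\bL$. By semisimplicity,
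$$Y/\ba(v)\bL\;\cong\;A\oplus\tau\bL\oplus\tau\bL.$$
This quotient contains $\varepsilon\bL$ at least three times, and contains $\bar\varepsilon\bL$.

We choose $z\in U^\perp\bar\varepsilon$ such that
$$\lambda(z,v)\kappa\ne0,\qquad\ba(z)\notin\ba(v)\bL.$$
The second condition can be met, since $\ba(U)=Y$. For the first, $v$ is hyperbolic, so (\ref{split}) gives $z'\in U^\perp$ with $\lambda(z',v)\kappa\ne0$. Then $\varepsilon r\lambda(z',v)\kappa\ne0$ for some $r$, and $z'\bar r\bar\varepsilon$ will do. Each condition thus excludes a proper subgroup of $U^\perp\bar\varepsilon$, and a group is not the union of two proper subgroups.

Next choose $u\in U\varepsilon$ with $\ba(u)\notin\ba(v)\bL+\ba(z)\bL$. The quotient of $Y$ by this sum still contains $\varepsilon\bL$ twice. So $u$ exists, and over $\C$ there is a plane all of whose non-zero vectors qualify. The isometry $E(u,z,q)$ changes $\ba(v)$ into
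$$\ba(v)+\ba(u)\bigl(\lambda(z,v)-q\lambda(u,v)\bigr)-\ba(z)\lambda(u,v).$$
The sum $\ba(v)\bL+\ba(z)\bL+\ba(u)\bL$ is direct. Multiplication by $\ba(z)$ is injective on $\bar\varepsilon\bL$, which contains $\lambda(u,v)$. Multiplication by $\ba(u)$ is injective on $\varepsilon\bL$, which contains $\lambda(z,v)$. So an element of the new annihilator lies in $A$, kills $\lambda(u,v)$, and then kills $\lambda(z,v)$. The new annihilator does not contain $\kappa$, and Lemma~\ref{sieve} applies.

\smallskip
\emph{Step 2: we make $a=1$.} For $r\in\Lambda$ and $i\ne j$, the isometries $E(e,x_i\bar r,0)$, $E(y_ir,e^*,0)$ and $E(y_ir,x_j,0)$ each fix $e$ or $e^*$. Each changes one entry of $\ba(v)$, namely
\begin{equation}\label{moves}
a\mapsto a+r\alpha_i,\qquad\alpha_i\mapsto\alpha_i+\tau ra,\qquad\alpha_i\mapsto\alpha_i+\tau r\alpha_j.
\end{equation}
Write $a=1-\sum_{j=1}^kp_j\tau q_j$. We use induction on $k$.

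Let $Y'=\bigl(\sum_jp_j\tau\Lambda\bigr)\oplus\tau\Lambda$. This additive group acts on triples by
$$(a,\alpha_1)\longmapsto(a,\alpha_1)+w\alpha_2\qquad(w\in Y'),$$
leaving $\alpha_2$ fixed. These are products of the moves (\ref{moves}). They change the $q_j$, but not the $p_j$ or their number. We claim that they can make the pair $(a,\alpha_1)$ unimodular, and again we use Lemma~\ref{sieve}.

Over a test ring, suppose that $A=\Ann(a,\alpha_1)\ne0$, and choose $\kappa$ and $\varepsilon$ as before. The quotient of $\bL\oplus\tau\bL$ by $(a,\alpha_1)\bL$ is isomorphic to $A\oplus\tau\bL$, so it contains $\varepsilon\bL$ twice. The module $Y'$ maps onto this quotient, because $a\bL+\sum p_j\tau\bL=\bL$. So there is $u\in Y'\varepsilon$ outside $(a,\alpha_1)\bL$, and over $\C$ there is a punctured plane of such vectors. Since the triple is unimodular, $\alpha_2\kappa\ne0$; choose $r$ with $\varepsilon r\alpha_2\kappa\ne0$. For $w=ur$, the new annihilator consists of the elements of $A$ which kill $\varepsilon r\alpha_2$. It is smaller than $A$, and the claim follows.

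Once $(a,\alpha_1)$ is unimodular, the moves (\ref{moves}) can give $\alpha_2$ any value in $\tau\Lambda$. Make $\alpha_2=\tau q_k$, and add $p_k\alpha_2$ to $a$. This removes the last term of $1-a$, and the triple is still unimodular.
\end{proof}

\section{The topological type of $B$}\label{sec:top}

Let $\lambda$ be the equivariant intersection form on $\pi_2(W)$. It is even, since the universal cover of $W$ is spin.

\begin{prop}\label{planes}
If $(X,L)$ has a deep degeneration, then $\pi_2(W)$ contains vectors satisfying {\rm(\ref{handles})}, where $t$ is a meridian.
\end{prop}

\begin{proof}
Outside a discrete set of parameters, the fibers of the family are smooth and are embedded by $10$-jet ample systems. Their generic branch curves form a connected equisingular family. So we may replace $X$ by a general fiber close to the singular one.

A general projection of the singular fiber has local degree two at the given point. By Bertini's theorem, the other points with the same image are smooth and unramified. So the germ is a double cover of the plane, and its branch germ is isomorphic to $x^3+y^{12}=0$, since it has the same Tjurina algebra. The nearby double cover is smooth, and hence so is its branch curve. Thus, in a small ball, $B$ is a Milnor fiber $\Phi$ of $x^3+y^{12}$. This is the fiber surface of the $(3,12)$ torus link, pushed into the ball.

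Let $Q\subset W$ be the exterior of $\Phi$ in the ball. Then $\pi_1(Q)=\langle t\rangle\cong\Z$ and $\pi_2(Q)=H_1(\Phi)\otimes\Z[t^{\pm1}]$. For $u,w\in H_1(\Phi)$ we have
$$\lambda(u,w)=\tau\Se(u,w)+\bar\tau\Se(w,u),$$
where $\Se$ is the Seifert form. This is computed in \cite[proof of Lemma 5.4]{COT}, and the computation does not use that the boundary is connected.

By \cite{Sa}, $H_1(\Phi)=(\Z^2)^{11}$, and up to sign and transposition, which do not affect the conclusion,
$$\Se(u,w)=\sum_{j=1}^{11}u_j^{T}Pw_j-\sum_{j=1}^{10}u_j^{T}Pw_{j+1},\qquad P=\begin{pmatrix}1&-1\\0&1\end{pmatrix}.$$
Define four vectors by listing their non-zero entries:
$$\begin{array}{lll}
x_1:&(0,1),\ (1,2),\ (2,2),\ (2,1),\ (1,0)&\text{in positions }1,\dots,5,\\
x_2:&(1,1),\ (2,1),\ (2,0),\ (1,-1),\ (0,-1)&\text{in positions }7,\dots,11,\\
z_1:&(-1,0)&\text{in position }6,\\
z_2:&(-1,-1)&\text{in position }6.
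\end{array}$$
For both $i$ we get $\Se(x_i,x_i)=(1+3+4+3+1)-(2+4+4+2)=0$. Also $\Se(x_1,z_1)=\Se(z_2,x_2)=1$. All other values of $\Se$ on these vectors which involve $x_1$ or $x_2$ are zero.

Replace $z_2$ by $-z_2t$. Then $\lambda(x_i,x_j)=0$ and $\lambda(x_i,z_j)=\delta_{ij}\tau$. Moreover $\lambda(z_i,z_j)=\tau c_{ij}+\bar\tau\bar c_{ji}$, for some $c_{ij}\in\Z[t^{\pm1}]$. The vectors $y_j=z_j-\sum_ix_i\bar c_{ji}$ give the first line of (\ref{handles}), in $Q$ and hence in $W$.

For the second line, let $\partial_0Q=\Phi\times S^1\subset\partial W$. By Alexander duality $H_2(Q;\Z)$ is generated by tori in $\partial_0Q$. So every class in $\pi_2(Q)$ maps to zero in $H_2(Q,\partial_0Q;\Z)$. By the exact sequence of the infinite cyclic cover, its image in $H_2(Q,\partial_0Q;\Z[t^{\pm1}])$ is divisible by $\tau$. So is its image in $H_2(W,\partial W;\Lambda)$, and its intersection numbers with $\pi_2(W)$ lie in $\bar\tau\Lambda=\tau\Lambda$.
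\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Clearly (c) implies (b). The homeomorphism type of the pair determines $d$, $c$, $\delta$ and $g$, and it determines $n$ through the order of $G$. By (\ref{numbers}), (b) implies (a).

Assume (a), and let $(X_1,L_1)$ be the pair with a deep degeneration. By Theorem~\ref{stable}, for some $k$ there is a homeomorphism
$$W^\#=W_1\#k(S^2\times S^2)\;\cong\;W_2\#k(S^2\times S^2)$$
extending $\varphi$ on the boundary. We show that if $k\ge1$, then $k$ can be lowered. Let $V=\pi_2(W^\#)$.

Every hyperbolic vector $v\in V$ has an isotropic dual, since $\lambda$ is even. As $G$ is finite, Freedman's hyperbolic embedding theorem (see \cite{PRT}) gives a splitting $W^\#\cong W_v\#(S^2\times S^2)$, in which $v$ is the class of a factor. Suppose that $\lambda(v,w)=\pm1$, and take any such splittings for $v$ and $w$. Attach $3$-handles to the two ends of $W^\#\times[0,1]$, along the spheres $v$ and $w$. The result is a cobordism from $W_v$ to $W_w$, with one trivially attached $2$-handle and one $3$-handle, of incidence number $\pm1$. It is an $s$-cobordism, and so is a product \cite[Theorem 7.1A]{FQ}. Hence $W_v$, relative to its boundary, depends only on the component of $v$ in the graph.

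Let $e_j,e_j^*$ be the factors of the summands on the side of $W_1$, with $e=e_1$ and $e^*=e_1^*$. Let $v$ be a factor of one summand on the side of $W_2$. Let $a_j,b_j\in\Z$ be the augmentations of the coefficients of $e_j,e_j^*$ in $v$. The form on $\pi_2(W_1)$ takes values in $I$, so these integers are coprime and $\sum a_jb_j=0$.

For each $j\ge2$, diagonalize the matrix $\left(\begin{smallmatrix}a_1&a_j\\-b_j&b_1\end{smallmatrix}\right)$ by elementary row and column operations. Each operation is induced by an isometry of $V$ which fixes $e$ or $e^*$. We are left with $a_j=b_j=0$ for $j\ge2$, and with $(a_1,b_1)=(\pm1,0)$ or $(0,\pm1)$. Exchanging $e$ and $e^*$, or changing the sign, also preserves the component of $e$. So we may assume that $\lambda(V,v-e)\subseteq I$. By Proposition~\ref{planes} and Theorem~\ref{cancel}, $v$ is connected to $e$. This lowers $k$ by one.

Thus $\varphi$ extends to a homeomorphism $(\CP^2,B_1)\to(\CP^2,B_2)$. It takes $[B_1]$ to $[B_2]$, so it acts trivially on homology. It is then isotopic to the identity, by the theorem of Perron and Quinn (\cite{Pe}, \cite{Qu}; see also \cite{GGHKP}). The kernel of $\psi$ is the center of $G$, and meridians go to meridians. So the two monodromies agree up to a numbering of the sheets. The homeomorphism therefore lifts to the unramified covers, and to their completions $X_i$ and $\Gal{(X_i)}$.
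\end{proof}

\section{Surfaces with a common projection}\label{sec:ex}

\begin{proof}[Proof of Theorem \ref{bir}]
We add one more surface $Y_0$ to the list. Let $\chi=p_g+1\ge2$. Consider the Weierstrass surfaces $z^2=x^3+P(y)$ in a $\CP^2$-bundle over $\CP^1$, where $P$ is a binary form of degree $6\chi\ge12$. If $P$ has simple roots, the surface is smooth and simply connected, with geometric genus $p_g$. Let $Y_0^*$ be the surface for which $P$ has one root of order $12$, and all other roots simple. We take $Y_0$ to be a smooth surface of the family, close to $Y_0^*$.

For a large integer $\nu$, we will blow up $Y_j$ at $r=K_{Y_j}^2+\nu$ points. The resulting surfaces $X_j$ all have $K^2=-\nu$ and $c_2=12\chi+\nu$.

We omit the index $j$. Fix a very ample divisor $H$ on $Y$, and let $u$ be the least integer with $u^2H^2\ge r$. Choose the $r$ points in the intersection of two general members of $|uH|$. Let $E_1,\dots,E_r$ be the exceptional curves. The class $D_v=vH-\sum E_i$ is nef for $v=u$, and ample for large $v$. So it is ample for every real $v>u$. Consider the ratio
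$$\frac{KD_v}{\sqrt{D_v^2}}=\frac{vKH+r}{\sqrt{v^2H^2-r}}.$$
As $v\to\infty$, it tends to a number independent of $\nu$. At $v=2u$, it tends to infinity with $\nu$. So for large $\nu$ it takes a common value $\rho$ on all the surfaces. We get real ample classes $h_j$ with $h_j^2=1$ and $Kh_j=\rho$, each having equal multiplicities at all its points.

For $j=0$ we make these choices on $Y_0^*$, with $H$ coming from the $\CP^2$-bundle. We extend the points to sections of a smoothing over a disc. We then choose $Y_0$ so close to $Y_0^*$ that $h_0$ is still ample.

Let $T$ be large. On each surface choose an integral class
$$L_j'=aH-\textstyle\sum m_iE_i=Th_j+O(1),$$
with $m_{2i-1}=m_{2i}$ for $i\le4$, and with $m_{10}=m_9+1$. Adjust $m_{11}$ so that $KL'_j=\lfloor\rho T\rfloor$. The numbers $(L'_j)^2=T^2+O(T)$ have the same parity, by the adjunction formula. Let $n$ be the smallest of them. By Lagrange's theorem, $(L_j')^2-n=2\sum_{i=1}^4u_i^2$ with $u_i=O(\sqrt T)$. Put
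$$L_j=L_j'+\sum_{i=1}^4u_i(E_{2i-1}-E_{2i}).$$
Then $L_j^2=n$ and $KL_j=\lfloor\rho T\rfloor$ for all $j$. Each pair is primitive, because $E_9$ and $E_{10}$ map to $(m_9,-1)$ and $(m_9+1,-1)$.

Since $L_j=Th_j+o(T)$, Fujita's vanishing theorem shows that for large $T$ the bundle $L_j$ is $k_0$-jet ample, with no higher cohomology. For the same reason $L_0$ is very ample, with no higher cohomology, on the blow-up of $Y_0^*$. After removing a discrete set of other parameters, $L_0$ embeds the family. So $(X_0,L_0)$ has a deep degeneration. Now apply Theorem~\ref{main} to $X_0$ and each $X_j$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{exotic}]
Apply Theorem~\ref{bir} with $p_g=3$. Take a double plane branched along a smooth octic, which is minimal of general type with $K^2=2$. For $p=1,\dots,l-1$, take a minimal simply connected projective elliptic surface $E(4)_p$, with one fiber of multiplicity $p$ and no other multiple fiber.

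The Seiberg--Witten polynomial of $E(4)_p$ is $(x^p-x^{-p})^3/(x-x^{-1})$ \cite{FS}, which has $3p$ terms. The double plane has two basic classes, and each blow-up doubles the number. So our surfaces have $3p\cdot2^\nu$ and $8\cdot2^\nu$ basic classes, and these numbers are distinct.

Suppose that two pairs $(\CP^2,B_i)$ and $(\CP^2,B_j)$ are diffeomorphic. As in the proof of Theorem~\ref{main}, the diffeomorphism lifts to the covers. After making it linear in thin tubes around the smooth part of the curves, we get a homeomorphism $X_i\to X_j$ which is a diffeomorphism outside a finite set. So $X_j$ is a connected sum of $X_i$ with homotopy spheres. This does not change the Seiberg--Witten invariants, and hence $i=j$. Finally, cuspidal curves of the same braid monodromy type give diffeomorphic pairs \cite{KT}.
\end{proof}

We close with a remark on the hypotheses of Theorem~\ref{main}. The degeneration cannot simply be omitted. On a del Pezzo surface of degree one, the number of $k_0$-jet ample classes $L$ of norm at most $T$ which form primitive pairs grows at least like $T^8$. The numbers $(L^2,KL)$ take only $O(T^3)$ values. Homeomorphic pairs $(\CP^2,B)$ require an isometry of $H^2$ taking $(K,L_1)$ to $\pm(K,L_2)$, and the isometries which preserve $\pm K$ form a finite group. So (a) does not imply (b) when $p_g=0$.

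We do not know whether the condition $p_g>0$ alone is enough. We have also not treated imprimitive pairs, which include the pluricanonical ones. There the group of the complement is larger, and the image of $H_2(X,\Z)$ in $\Z^2$ is a further invariant. It is natural to ask whether it is the only one.

\end{document}
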